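\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\sr}{\operatorname{sr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{On The Number Of Simple Modules In A $2$-Block}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{block, Brauer character, sectional rank, number of conjugacy classes}
\subjclass[2020]{20C20, 20C33, 20E45}

\begin{abstract}
Let $B$ be a $2$-block of a finite group whose defect groups are non-trivial and have sectional rank $r$. We show that $B$ has fewer than $2^{r}$ irreducible Brauer characters. This proves the conjecture of Malle and Robinson for the prime $2$, in a form which is sharp for every $r$. One ingredient is a bound of non-coprime $k(GV)$ type for the number of classes of elements of odd order in a linear group of characteristic $2$.
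\end{abstract}
\maketitle

\section{Introduction}

The problem studied here is a modular counterpart of Brauer's $k(B)$-conjecture, which bounds the number $k(B)$ of ordinary irreducible characters in a $p$-block $B$ by the order of a defect group $D$. For $p$-solvable groups Nagao \cite{N} reduced that conjecture to the inequality $k(GV)\le |V|$ for a faithful module $V$ of a group $G$ of coprime order. The proof of this inequality was completed in \cite{GMRS}.

Let $l(B)$ be the number of irreducible Brauer characters in $B$. Let $\sr(D)$ be the sectional rank of $D$, that is, the largest rank of an elementary abelian section of $D$. Malle and Robinson \cite{MR} conjectured that
$$l(B)\le p^{\sr(D)}$$
for every $p$-block of every finite group. Unlike Brauer's bound, this one need not grow with $|D|$. It is also badly suited to induction, because the sectional rank is not additive in extensions.

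Malle and Robinson deduced the conjecture for $p$-solvable groups from the $k(GV)$ theorem, and verified it for many blocks of quasi-simple groups. Hollenbach \cite{Ho} treated the quasi-isolated blocks of exceptional groups at bad primes, apart from two unipotent cases in type $E_8$. We know of no reduction of the conjecture to simple groups in the literature. For groups with a large normal $p$-subgroup one is led to the non-coprime $k(GV)$-problem \cite{KR,GT}. More precisely, one meets the question of Guralnick and Mar\'oti \cite{GM} whether a completely reducible linear group on $V$ has at most $|V|$ conjugacy classes.

Our main result settles the conjecture for the prime $2$.

\begin{thm}\label{main}
Let $B$ be a $2$-block of a finite group with defect group $D\ne1$. Then $l(B)<2^{\sr(D)}$.
\end{thm}

The principal blocks of $AGL(1,2^{r})$ and of $SL(2,2^{r})$ have $2^{r}-1$ simple modules, so the bound is best possible for every rank.

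The next result is the statement on linear groups which the proof requires. For a finite group $G$ let $l(G)$ be the number of its conjugacy classes of elements of odd order.

\begin{thm}\label{linear}
Let $V$ be a non-zero finite vector space of characteristic $2$ and let $G\le GL(V)$. Then $l(G)<|V|$.
\end{thm}

Theorem \ref{main} also bounds $k(B)$ in terms of the class number of the defect group.

\begin{thm}\label{ordinary}
Let $B$ be a $2$-block of a finite group with defect group $D\neq1$. Then $k(B)<2^{\sr(D)}k(D)$.
\end{thm}

Both main proofs rest on an inequality for subgroups of wreath products, proved in Section 3. The idea of counting invariant classes of the base group goes back to Keller \cite{Ke}. We sum these counts by comparing them with the probabilities of disjoint events. This handles the cases in which the argument of \cite[Section 8]{GM} has no room to spare. In Section 6 we replace components of Lie type by Levi subgroups, using the equivalence of Bonnaf\'e and Rouquier together with automorphisms, as Ruhstorfer \cite{Ru2} does for the Alperin--McKay conjecture. We do not show that this replacement preserves the defect group. It does preserve $l(B)$, and enough of the defect group to bound the rank from below.

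The proofs use the Classification of Finite Simple Groups. We prove nothing here for odd primes.

\section{Counting commuting pairs}

All groups without boldface names are finite. Blocks and Brauer characters are taken over an algebraically closed field $\F$ of characteristic $2$. We write $p(n)$ for the number of partitions of $n$.

If $G$ acts on a finite set $X$, put $\kappa(G,X)=\sum_{x}l(G_{x})$, where $x$ runs over orbit representatives. This is the number of $G$-orbits on pairs $(a,x)$ with $a$ of odd order and $x\in X^{a}$. By the Orbit-Counting Lemma,
$$\kappa(G,X)=\frac{1}{|G|}\sum_{(a,y)}|X^{\langle a,y\rangle}|,$$
where the sum is over commuting pairs in $G$ with $a$ of odd order. Thus $\kappa(G,X)\le|X|\,l(G)$. If $G$ is solvable with Hall $2'$-subgroup $G_0$, then $\kappa(G,X)\le\kappa(G_0,X)$, and in particular $l(G)\le|G|_{2'}$.

The following is the modular form of the lemmas of Gallagher and Nagao. It holds because at most $l(G_\theta/N)$ irreducible Brauer characters of $G$ lie over a given $\theta\in\IBr(N)$.

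\begin{lem}\label{clifford}
Let $N\lhd G$ and let $X\subseteq\IBr(N)$ be $G$-invariant. Then at most $\kappa(G/N,X)$ members of $\IBr(G)$ lie over members of $X$. In particular $l(G)\le l(N)\,l(G/N)$.
\end{lem}

Let $N\lhd G$. Call $(g,h)$ \emph{admissible modulo $N$} if $gN$ has odd order and commutes with $hN$. For such a pair put
$$n_{N}(g,h;X)=\frac{1}{|N|}\sum_{(a,y)}|X^{\langle a,y\rangle}|,$$
summing over the commuting pairs in $gN\times hN$ with $a$ of odd order. Clearly
\begin{equation}\label{e1}
\kappa(G,X)=\frac{1}{|G:N|}\sum_{(gN,hN)}n_{N}(g,h;X).
\end{equation}

\begin{lem}\label{pairs}
Let $(g,h)$ be admissible modulo $N$.
\begin{enumerate}
\item For every $x\in\langle g,h\rangle$ we have $n_{N}(g,h;X)\le n_{N}(1,x;X)\le\kappa(N,X)$.
\item Let $X=X_{1}\times X_{2}$, and let $M\le N$ be a normal subgroup of $G$ acting trivially on $X_{1}$. Then
$$n_{N}(g,h;X)\le n_{N/M}(g,h;X_{1})\cdot\max n_{M}(a,y;X_{2}),$$
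where $(a,y)\in gN\times hN$ is admissible modulo $M$. In particular
\begin{equation}\label{e2}
\kappa(G,X_{1}\times X_{2})\le\kappa(G/M,X_{1})\,\kappa(M,X_{2}).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) Only the $N$-orbits on $X$ fixed by $g$ and $h$ contribute to the left side. Passing to a point stabilizer in each, we may assume that $X$ is a point. Then $n_{N}(g,h;X)$ is the number of $h$-invariant $N$-classes of elements of odd order in $gN$. This is the trace of $h$ on the space of $N$-invariant functions on these elements.

That space has a basis obtained by extending each $g$-invariant $\theta\in\IBr(N)$ to $\langle N,g\rangle$, and $h$ permutes this basis up to roots of unity. So the trace is at most the number of $\theta$ fixed by both $g$ and $h$. By Brauer's Permutation Lemma, the number of $\theta$ fixed by $x$ is $n_{N}(1,x;X)$, and this is at most $l(N)$.

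(2) Group the pairs in the defining sum by their images in $G/M$. For \eqref{e2} take $N=G$ and use (1).
\end{proof}

\begin{lem}\label{cycle}
Let a solvable group $A$ act on a set $Y$. Let $x\in A\wr S_{e}$ induce an $e$-cycle and normalize $M\le A^{e}$. Then $n_{M}(1,x;Y^{e})\le|Y|\,|A|_{2'}$.
\end{lem}

\begin{proof}
Let $(A_{i})$ be a chief series of $A$, and apply Lemma \ref{pairs} to the series $(M\cap A_{i}^{e})$. An element inducing an $e$-cycle centralizes at most $|A_{i}/A_{i+1}|_{2'}$ elements of odd order in the $i$-th layer, and it fixes at most $|Y|$ points of $Y^{e}$.
\end{proof}

\section{Wreath products}

Put $c=4^{1/3}<1.588$. Let $A$ act on a non-empty set $Y$. We say that $(A,Y)$ is \emph{$n$-bounded} if
$$\kappa(Q,Y^{t})<n^{t}\quad\text{for all }t\ge1\text{ and all }Q\le A\wr S_{t}.$$
When $Y$ is a point we say that $A$ is $n$-bounded.

\begin{lem}\label{wreath}
\begin{enumerate}
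\item A permutation group $T$ of degree $t$ satisfies $l(T)\le c^{t}$.
\item Let $n\ge4$ and $\beta\ge1$. The pair $(A,Y)$ is $n$-bounded if the following hold.
\begin{enumerate}
\item[(i)] $\kappa(X,Y)\le n-1$ for every subgroup $X$ of $A$.
\item[(ii)] $n_{M}(1,x;Y^{e})\le\beta$ whenever $e\ge2$ and $x\in A\wr S_{e}$ induces an $e$-cycle and normalizes $M\le A^{e}$.
\item[(iii)] $c\sqrt{\beta}/n+(1-1/n)^{2}/2<1$.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
We prove (1) and the inequality in (2) together, by induction on $t$.

For (1) we may assume by Lemma \ref{clifford} that $T$ is transitive and $t>1$. Take a minimal block of size $m>1$, allowing $m=t$. If $m=3$ then $T\le S_{3}\wr S_{t/3}$. By Lemma \ref{cycle}, conditions (i)--(iii) hold for $S_{3}$ acting on a point with $n=4$ and $\beta=3$. Hence $l(T)<4^{t/3}$ by induction.

Let $m\neq3$. Every subnormal subgroup $X$ of a primitive group of degree $m$ has $l(X)\le c^{m-1}$. Indeed, for $m=2,4,5,6$ we have $l(X)\le1,3,5,5$ respectively. For $m\ge7$ we have $l(X)\le p(m)\le c^{m-1}$, since any subgroup of a primitive group of degree $m$ other than $A_m$ and $S_m$ has at most $p(m)$ classes \cite[Theorem 3.1]{GaM}. The kernel of the action on blocks has a series with $t/m$ such factors. Thus $l(T)\le c^{(m-1)t/m}c^{t/m}=c^{t}$.

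For (2) let $Q\le A\wr S_{t}$, $N=Q\cap A^{t}$ and $T=Q/N$. Let $(g,h)$ be admissible modulo $N$, and let $\Gamma$ be the set of points moved by $g$ or $h$. Apply Lemma \ref{pairs}(2) to the orbits of $\langle g,h\rangle$ on $\{1,\dots,t\}$, one at a time. By (i), a fixed point gives a factor at most $n-1$. On a longer orbit $O$ the group $\langle g,h\rangle$ is abelian and transitive, so one of $g$, $h$ has no fixed point there. By Lemma \ref{pairs}(1), and Lemma \ref{pairs}(2) applied to the cycles of this element, $O$ gives a factor at most $\beta^{|O|/2}$. Therefore
$$n_{N}(g,h;Y^{t})\le(n-1)^{t-|\Gamma|}\beta^{|\Gamma|/2}.$$

Let $T_{\Gamma}$ be the subgroup of $T$ fixing every point outside $\Gamma$. Call $\Gamma$ \emph{closed} if $T_{\Gamma}$ moves every point of $\Gamma$. Only closed sets arise above. By (1), a given $\Gamma$ arises from at most $|T_{\Gamma}|\,l(T_{\Gamma})\le|T_{\Gamma}|c^{|\Gamma|}$ pairs. Put $\gamma=1-1/n$ and $\zeta=c\sqrt{\beta}/n$. Then \eqref{e1} gives
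\begin{equation}\label{e3}
\frac{\kappa(Q,Y^{t})}{n^{t}}\le\sum_{\Gamma\text{ closed}}\frac{\gamma^{t-|\Gamma|}\zeta^{|\Gamma|}}{|T:T_{\Gamma}|}.
\end{equation}

For each closed $\Gamma$ choose points $\omega_{1},\dots,\omega_{m}$ outside $\Gamma$, each moved by the pointwise stabilizer of the earlier ones, so that the pointwise stabilizer of all of them is $T_{\Gamma}$. Then $|T:T_{\Gamma}|$ is the product of the $m$ successive orbit lengths. If the $i$-th orbit has length $2$, its second point is fixed from the $i$-th step on. So that point lies outside $\Gamma$, and it differs from the points attached to the other steps. With $\rho=\gamma^{2}/2\ge\gamma/3$ we obtain
$$\gamma^{t-|\Gamma|}/|T:T_{\Gamma}|\le\rho^{m}.$$

Let $\Delta$ be a random subset which contains each point independently with probability $\rho$. The event that $\Delta$ misses $\Gamma$ and contains $\omega_{1},\dots,\omega_{m}$ has probability $(1-\rho)^{|\Gamma|}\rho^{m}$. When it occurs, the pointwise stabilizer of $\Delta$ is $T_{\Gamma}$, and this determines $\Gamma$. So these events are disjoint. Since $\zeta<1-\rho$ by (iii), the sum in \eqref{e3} is at most $1$, and it is less than $1$ if some closed set is non-empty. Otherwise $T=1$ and the sum is $\gamma^{t}<1$.
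\end{proof}

Condition (iii) holds when $n$ is a power of $2$ and $\beta\le n-1$; the left side is less than $0.97$ for $n=4$. It also holds when $n\ge64$ and $\beta\le n\log_{2}n$.

\begin{lem}\label{bounded}
\begin{enumerate}
\item If $A$ is solvable and $|Y|\,|A|_{2'}<2^{r}$, then $(A,Y)$ is $2^{r}$-bounded.
\item If $q=2^{f}$, then $\Gamma L(1,q)$ is $q$-bounded.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $r=1$ this is Lemma \ref{wreath}(1). Otherwise use Lemma \ref{cycle} and Lemma \ref{wreath}(2) with $\beta=2^{r}-1$.

(2) By (1) we may assume that $f$ is not a power of $2$. A subgroup of $\Gamma L(1,q)$ of odd order has fewer than $q$ classes \cite[Theorem 1.2]{GM}, which gives (i). For $f\ge6$ take $\beta=qf$, by Lemma \ref{cycle}.

Let $f=3$ or $5$. Then $\Gamma L(1,q)$ is a Frobenius group of odd order. We count the $x$-invariant classes of $M$ in (ii). Put $M_{0}=M\cap GL(1,q)^{e}$. Each element of $xM$ centralizes at most $q-1$ elements of $M_{0}$, so at most $q-1$ invariant classes lie in $M_{0}$. Any other invariant class maps to one of the $f-1$ non-trivial constant elements of $C_{f}^{e}$. Such an element acts on $M_{0}$ without fixed points, so its coset is a single class. Hence we may take $\beta=9$ for $q=8$ and $\beta=35$ for $q=32$, and (iii) holds in both cases.
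\end{proof}

\section{Linear groups}

In this section we prove Theorem \ref{linear}. We begin with quasi-simple groups.

\begin{lem}\label{degree}
Let $q$ be even. Let $L\le GL(d,q)$ be quasi-simple and absolutely irreducible, and not realizable over a smaller field. Put $S=L/Z(L)$. If $L\ne SL(d,q)$, then
$$l(S)\,|\Out(S)|_{2'}\le\frac58\cdot\frac{q^{d}}{q-1}.$$
\end{lem}

\begin{proof}
The right side increases with $q$, so it is at least $(5/8)2^{d}$.

Let $S$ be of Lie type over the field of order $q_{0}=2^{f}$, coming from an algebraic group of rank $r$. Then $l(S)\le q_{0}^{r}$ and $|\Out(S)|_{2'}\le f_{2'}(q_{0}+1)$. Suppose first that $q$ is a power of $q_{0}$. If $d\ge r+3$, the result follows from $f_{2'}(q_{0}^{2}-1)\le(5/8)q_{0}^{3}$. If $d=r+2$, then $S$ is $Sp(4,q_{0})$ or a Suzuki group, and $|\Out(S)|_{2'}\le f$ suffices. If $d=r+1$, then $L=SU(d,q_{0})$ and $q=q_{0}^{2}$, and the inequality again holds. Suppose next that the two fields meet in a field of order $q_{0}^{1/j}$ with $j\ge2$. Then $d\ge(r+1)^{j}$ by Steinberg's tensor product theorem (see \cite[Section 5.4]{KL}). This suffices, noting that $|\Out(S)|_{2'}\le f$ when $r=1$.

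For $S=A_{m}$ with $m\ge9$ we have $d\ge m-2$ \cite[Section 5.3]{KL} and $l(S)\le p(m)$. For $m=6,7$ we have $l(S)\le6$, and either $d\ge4$, or $d=3$ and $q\ge4$. A sporadic group or the Tits group has at most $194$ classes, and $d\ge9$ unless $S$ is $M_{22}$ or $J_{2}$. In those two cases $d\ge6$ and $k(S)\le21$ \cite{ATLAS,J}.

Finally let $S$ be of Lie type of rank $r$ over a field of odd order $q_{0}$, and not one of the groups above. The Landazuri--Seitz bounds \cite[Section 5.3]{KL} give $q_{0}^{r}\le2d+1$. Also $k(S)\le27.2\,q_{0}^{r}$ by \cite{FG}, and $|\Out(S)|_{2'}\le q_{0}^{r}$. This settles $d\ge16$. If $d\le15$, then either $S=PSL(2,q_{0})$ with $11\le q_{0}\le31$ and $k(S)=(q_{0}+5)/2$, or $S$ is one of
$$PSL(3,3),\ PSU(3,3),\ PSU(4,3),\ PSp(4,5),\ PSp(6,3),\ G_{2}(3).$$
These six groups have $12$, $14$, $20$, $34$, $74$, $23$ classes and satisfy $d\ge12$, $6$, $6$, $12$, $13$, $14$ respectively. The inequality holds in every case.
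\end{proof}

For $S=PSL(d,q)$ and $\delta=(d,q-1)$, counting restricted weights with trivial central character gives
\begin{equation}\label{e4}
\delta\,l(S)\le2q^{d-1},\qquad\text{and}\qquad l(S)=q\ \text{ if }d=2.
\end{equation}

\begin{lem}\label{primitive}
Let $H$ be a primitive irreducible group of linear transformations of a vector space $W$ over the field of order $2$. Then one of the following holds.
\begin{enumerate}
\item $H\le\Gamma L(1,|W|)$.
\item $SL(d,q)\le H\le\Gamma L(d,q)$, where $|W|=q^{d}$ and $SL(d,q)$ is quasi-simple.
\item $l(X)\le(5/8)|W|$ for every subnormal subgroup $X$ of $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be a subfield of $\mathrm{End}(W)$ which is maximal subject to being normalized by $H$. Put $|K|=q=2^{f}$, $H_{0}=C_{H}(K)$ and $Z=H\cap K^{*}$. We use the standard structure of primitive groups (see \cite[Section 7]{GM}). Unless (1) holds, the generalized Fitting subgroup of $H_{0}$ is a central product $ZE_{1}\cdots E_{m}$ with $m\ge1$. Each $E_{i}$ is quasi-simple, or extraspecial of order $r^{1+2a}$ for a prime $r$ dividing $q-1$, with different primes for different $i$. The irreducible $KE_{i}$-submodules of $W$ are isomorphic and absolutely irreducible, say of dimension $d_{i}$, and $|W|\ge q^{d_{1}\cdots d_{m}}$.

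If $E_{i}$ is quasi-simple, let $c_{i}=l(E_{i}/Z(E_{i}))\,|O_{i}|_{2'}$, where $O_{i}$ is the solvable group of outer automorphisms induced by $N_{H_{0}}(E_{i})$. If $E_{i}$ is extraspecial, let $c_{i}$ be $r^{2a}$ times the largest value of $l$ on a subgroup of $Sp(2a,r)$. By Lemma \ref{clifford},
\begin{equation}\label{e5}
l(X)\le f_{2'}\,(q-1)\,c_{1}\cdots c_{m}\,l(T)
\end{equation}
for some permutation group $T$ of degree $m$.

For extraspecial $E_i$ we have $d_{i}=r^{a}$. Then $c_{i}\le27$ if $d_{i}=3$, and $c_{i}\le81\cdot405$ if $d_{i}=9$. The latter holds because each composition factor $S$ of a subgroup of $Sp(4,3)$ has $l(S)\le|S|_{2'}$. In the other cases we use $c_{i}\le r^{2a}|Sp(2a,r)|$. It follows that
\begin{equation}\label{e6}
f_{2'}c_{i}\le(5/8)q^{d_{i}-1}\quad\text{unless }(d_{i},q)=(3,4).
\end{equation}
If $E_{i}$ is a special linear group on its natural module, then $O_{i}$ consists of diagonal automorphisms. So Lemma \ref{degree}, \eqref{e4} and \eqref{e6} show that $c_{i}\le2q^{d_{i}-1}$ for all $i$. Moreover $c_{i}\le q$ and $q\ge4$ when $d_{i}=2$.

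Let $m=2$, so that $l(T)=1$. According as two, one or none of the $d_{i}$ equal $2$, the right side of \eqref{e5} is at most $fq^{3}$, $2fq^{d_{1}+d_{2}-1}$ or $4fq^{d_{1}+d_{2}-1}$. Each of these is at most $(5/8)q^{d_{1}d_{2}}$. For $m\ge3$ use $l(T)\le4^{m-2}$. A further factor multiplies our bound by at most $8q^{d_{i}-1}$, and multiplies $q^{d_{1}\cdots d_{m}}$ by at least $q^{4(d_{i}-1)}$. So (3) holds whenever $m\ge2$.

Let $m=1$ and let $E_{1}$ be extraspecial. Then (3) follows from \eqref{e6} unless $(d_{1},q)=(3,4)$. In that case $H$ is solvable, with a non-abelian Hall $2'$-subgroup of order dividing $81$. Thus $l(X)\le33<(5/8)64$.

Finally let $m=1$ and let $L=E_{1}$ be quasi-simple. Put $d=d_{1}$ and $S=L/Z(L)$. Let $q_{1}$ be the order of the field generated by the traces of $L$, and write $q=q_{1}^{j}$. The group $C_{H}(L)/Z$ embeds in the Galois group of $K$ over that field. Hence
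$$l(X)\le j_{2'}\,(q-1)\,l(S)\,|\Out(S)|_{2'}.$$
We have $j_{2'}(q-1)/(q_{1}-1)\le(q/q_{1})^{d}$, so Lemma \ref{degree} gives (3) unless $L=SL(d,q_{1})$. In that case \eqref{e4} shows that $l(S)|\Out(S)|_{2'}$ is at most $q_{1}^{d}$, and at most $q_{1}^{2}/2$ if $d=2$. This gives $l(X)\le|W|/2$ if $j\ge2$ or $|W|\ge q^{2d}$. Otherwise (2) holds.
\end{proof}

We now prove Theorem \ref{linear} by induction on $|V|$, working over the prime field. Suppose that $V$ has a proper non-zero submodule $W$. Then $C_{G}(W)$ acts on $V/W$ with kernel a $2$-group, and Lemma \ref{clifford} gives $l(G)<|W|\,|V/W|$.

So let $V$ be irreducible. Then $V=W^{t}$ and $G\le H\wr S_{t}$, where $H$ is the primitive group induced on $W$ by its stabilizer. Case (1) of Lemma \ref{primitive} is covered by Lemma \ref{bounded}(2).

In case (2) the group $M=G\cap SL(d,q)^{t}$ has a series whose $t$ factors are normal subgroups of $SL(d,q)$. Thus $l(M)\le q^{(d-1)t}$. Since $G/M$ embeds in $\Gamma L(1,q)\wr S_{t}$, we get $l(G)<q^{(d-1)t}q^{t}=|V|$.

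In case (3) the base group of $G$ has a series whose $t$ factors are subnormal in $H$. By Lemma \ref{wreath}(1), $l(G)\le(5|W|/8)^{t}c^{t}<|V|$.

This proves Theorem \ref{linear}.

\section{Blocks of quasi-simple groups}

Let $L$ be quasi-simple and let $b$ be a block of $L$ with non-central defect groups. Put $\bar L=L/O_{2}(Z(L))$. We identify $b$ with the block of $\bar L$ which it dominates, and we let $P$ be a defect group of the latter. Let $\Gamma$ be the stabilizer of $b$ in $\Aut(\bar L)$. Let $\Gamma[b]$ be Dade's normal subgroup, consisting of the elements which act on $\F\bar Lb$ as inner automorphisms.

We call $b$ \emph{good} if $\Gamma$ has a normal subgroup $\Gamma_{0}$ such that
\begin{itemize}
\item $\Inn(\bar L)\le\Gamma_{0}\le\Gamma[b]$, and $\Gamma_{0}/\Inn(\bar L)$ has odd order;
\item $\Gamma_{0}$ acts trivially on the Sylow $2$-subgroup of the Schur multiplier of $L/Z(L)$;
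\item $(\Gamma/\Gamma_{0},\IBr(b))$ is $2^{\sr(P)}$-bounded.
\end{itemize}

Suppose that $L$ is a quotient of $\bG^{F}$, where $\bG$ is simple and simply connected of odd characteristic. Then $b$ lies in a union of Lusztig series $\cE_{2}(\bG^{F},s)$, with $s$ a semisimple element of odd order in the dual group $\bG^{*}$. Write $C(s)$ for its centralizer. The block is \emph{isolated} if $C^{\circ}(s)$ lies in no proper Levi subgroup of $\bG^{*}$.

\begin{thm}\label{good}
The block $b$ is good, except possibly when the universal cover of $L$ is a group $\bG^{F}$ as above and $b$ is not isolated.
\end{thm}

The proof occupies the rest of this section. Put $S=L/Z(L)$.

\smallskip
\noindent\emph{Alternating and sporadic groups.}
Let $S$ be alternating or sporadic, or one of ${}^{2}F_{4}(2)'$, $G_{2}(3)$, $\Omega(7,3)$, $PSU(4,3)$. Then $\Out(S)$ is a $2$-group. Take $\Gamma_{0}=\Inn(\bar L)$. By Lemma \ref{bounded}(1) it is enough that $l(b)<2^{\sr(P)}$.

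A block of $A_{n}$ of weight $w\ge2$ has a Sylow $2$-subgroup of $A_{2w}$ as a defect group. If $w$ is odd, then $l(b)=p(w)<2^{w-1}\le2^{\sr(P)}$. If $w$ is even, then $l(b)=p(w)+p(w/2)<2^{w}\le2^{\sr(P)}$ (see \cite{O}). For the finitely many remaining groups $\bar L$, the inequality is read off from the character tables and the known defect groups; see \cite{ATLAS,MR}.

\smallskip
\noindent\emph{Characteristic $2$.}
Let $S$ be of Lie type over the field of order $q=2^{f}$, coming from an algebraic group of rank $r$. Again take $\Gamma_{0}=\Inn(\bar L)$. Here $P$ is a Sylow $2$-subgroup. The set $Y=\IBr(b)$ is labelled by the restricted weights with a given central character, the Steinberg weight being omitted. Diagonal automorphisms fix these labels.

Let $S$ be $SL(2,q)$ or a Suzuki group. Then $\sr(P)\ge f$ and $\Out(S)=C_{f}$. The $C_{f}$-set $Y$ consists of the proper subsets of $\mathbb{Z}/f$, so it is isomorphic to the set of characters of $GL(1,q)$. Hence $\kappa(Q,Y^{t})=l(GL(1,q)^{t}\rtimes Q)$, and Lemma \ref{bounded}(2) applies.

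Let $S$ be $PSL(3,q)$ or $PSU(3,q)$, and let $\delta\in\{1,3\}$ be the number of outer diagonal automorphisms. Then $\sr(P)\ge2f$ and $|Y|=(q^{2}-1)/\delta$. If $f$ is a power of $2$, use Lemma \ref{bounded}(1). Otherwise $q\ge8$, and we use Lemma \ref{wreath}(2) with $n=q^{2}$ and $\beta=nf$. It is enough to check (i) for $X$ of odd order. If $X$ consists of diagonal automorphisms, then $\kappa(X,Y)\le\delta|Y|=n-1$. If not, then \eqref{e2} gives
$$\kappa(X,Y)\le\delta\big(|Y|/3+fq^{2/3}\big)\le n-1,$$
since a non-trivial field automorphism of odd order fixes at most $q^{2/3}$ weights.

In the other cases $|Y|\le q^{r}$, or $|Y|\le q^{2}$ for ${}^{2}F_{4}(q)$. The unipotent radical of a suitable maximal parabolic subgroup shows that $2^{\sr(P)}\ge q^{r+1}$, or $2^{\sr(P)}\ge q^{3}$ for ${}^{2}F_{4}(q)$. If $|\Out(S)|_{2'}>f$, then $S$ has type $A_{r}$ with $r\ge4$, $D_{4}$ or $E_{6}$, possibly twisted. In these cases $2^{\sr(P)}\ge q^{r+2}$ and $|\Out(S)|_{2'}<q^{2}$. So Lemma \ref{bounded}(1) always applies.

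\smallskip
\noindent\emph{Isolated blocks in odd characteristic.}
By \cite[Theorem 21.14]{CE}, \cite{E} and \cite{KM}, the isolated blocks of non-central defect are the following.
\begin{enumerate}
\item[(a)] Principal blocks.
\item[(b)] Blocks with $s\ne1$ and defect groups of order $|C(s)^{F}|_{2}$ in $\bG^F$. Here $\bG$ is exceptional, and the possible centralizers are listed in the table below.
\item[(c)] Blocks attached to the cuspidal characters $E_{6}[\theta^{\pm1}]$ or ${}^{2}E_{6}[\theta^{\pm1}]$. There are two unipotent ones in $E_{7}$, two unipotent ones in $E_{8}$, and two in each series of $E_{8}$ with $C(s)$ of type $E_{6}A_{2}$.
\end{enumerate}
The same results show that isolated blocks of central defect occur only for types whose simply connected group has centre of odd order.

Let $\Gamma_{0}$ be generated by $\Inn(\bar L)$ and the elements of odd order in $\Gamma[b]$. The group $\Out(S)$ has a normal $2$-complement unless $S=P\Omega^{+}(8,q)$. In that case no triality automorphism lies in $\Gamma[b]$, because triality moves unipotent characters. So $\Gamma_{0}$ has the first two required properties. Put $\alpha=|\Gamma:\Gamma[b]|_{2'}$. By Lemma \ref{bounded}(1) it suffices to prove that
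\begin{equation}\label{e7}
\alpha\,l(b)<2^{\sr(P)}.
\end{equation}

We use two facts about $\Gamma[b]$. First, for the principal block it contains every automorphism of odd order which centralizes $P$ \cite{A,D2}. Second, let $(P,b_{P})$ be a maximal Brauer pair. By \cite{D1,Mu}, $\Gamma[b]$ is generated by $\Inn(\bar L)$ and the kernel of a homomorphism
$$C_{\Gamma}(P,b_{P})\to\mathrm{Hom}\big(N_{\bar L}(P,b_{P})/PC_{\bar L}(P),\F^{*}\big).$$
With the Frattini argument this gives
\begin{equation}\label{e8}
\alpha\le|N_{\Gamma}(P,b_{P}):C_{\Gamma}(P,b_{P})|_{2'}\le|\Aut(P)|_{2'}.
\end{equation}

We also use an argument of Geck and Hiss \cite{GH1}. Let $G$ be a finite reductive group whose algebraic group has connected centre. Let $\chi\in\cE(G,st)$, where $t$ is a $2$-element of $C(s)$. Then
\begin{quote}
$(*)$\quad if $C(st)$ has only factors of type $A$, or if $t\in Z^{\circ}(C(st))$, then on elements of odd order $\chi$ is a linear combination of members of $\cE(G,s)$.
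\end{quote}
In the first case $\chi$ is a combination of Deligne--Lusztig characters. In the second it is, up to sign, Lusztig induced from $\hat t\psi$, where $\hat t$ is a linear character of $2$-power order of a Levi subgroup and $\psi$ lies in the series of $s$. In both cases $t$ may be dropped on elements of odd order.

\smallskip
\emph{Case (a).} Field automorphisms of odd order centralize a subfield subgroup of odd index. For ${}^{3}D_{4}$ one uses a subgroup of type $G_{2}$ instead. Diagonal automorphisms of odd order also centralize a Sylow $2$-subgroup, modulo inner ones. In type $A$ use scalars on a summand of $2$-power dimension, and in type $E_{6}$ use the centre of a Levi subgroup of type $D_{5}$. Thus $\alpha=1$, except that $\alpha\le3$ for $P\Omega^{+}(8,q)$.

If $S$ has a section which is a direct product of $m$ groups $PSL(2,q^{i})$, then $2^{\sr(P)}\ge4^{m}$. We compare this with $l(b)$.

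For $PSL(n,q)$ and $PSU(n,q)$ take $m=\lfloor n/2\rfloor$. By \cite{KT,De}, $l(b)$ is the sum, over the partitions $\lambda$ of $n$, of the $2$-part of $\gcd(q\mp1,\lambda_{1},\lambda_{2},\dots)$. This is at most $3$, $3$, $9$, $7$ for $n=2,3,4,5$, and at most $n_{2}\,p(n)<4^{m}$ for $n\ge6$.

For the other classical groups, the principal block of the adjoint group has as many simple modules as that group has unipotent classes \cite{Ge}. This number is $5$ for $B_{2}$, at most $2^{n+1}$ for $B_{n}$ and $C_{n}$, and at most $2^{n}$ for $D_{n}$ and ${}^{2}D_{n}$. Passing to $S$ multiplies it by at most the index of $S$, which is $2$ or $4$. We may take $m=n$ for $B_{n}$, $C_{n}$ and untwisted $D_{4}$, and $m=n-1$ otherwise. Now \eqref{e7} follows; for untwisted $D_{4}$ it reads $3\cdot64<256$, and for ${}^{2}D_{4}$ the index is $2$.

For $G_{2}$, ${}^{3}D_{4}$, $F_{4}$, $E_{6}$ (either form), $E_{7}$, $E_{8}$ we have $l(b)\le9$, $8$, $28$, $27$, $2\cdot64$, $131$ by \cite{GH2} and $(*)$. We may take $m=2,2,4,4,7,8$ respectively. For ${}^{2}G_{2}$ we have $l(b)=5$ and $\sr(P)=3$.

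\smallskip
\emph{Case (b).} We claim the following bounds, in which twisted forms are included.

\begin{center}
\begin{tabular}{|c|c|ccc|}
\hline
$\bG$ & $C^{\circ}(s)^{F}$ & $l(b)\le$ & $\alpha\le$ & $\sr(P)\ge$\\
\hline
$G_{2}$ & $A_{2}(q)$ & $3$ & $1$ & $2$\\
$F_{4}$ & $A_{2}(q)^{2}$ & $9$ & $1$ & $4$\\
$E_{6}$ & $A_{2}(q)^{3}$ & $17$ & $3$ & $6$\\
$E_{6}$ & $A_{2}(q^{2})A_{2}(q)$ & $9$ & $1$ & $4$\\
$E_{6}$ & $A_{2}(q^{3})$ & $3$ & $1$ & $2$\\
$E_{7}$ & $A_{5}(q)A_{2}(q)$ & $66$ & $3$ & $8$\\
$E_{8}$ & $A_{8}(q)$ & $30$ & $1$ & $8$\\
$E_{8}$ & $A_{4}(q)^{2}$ & $49$ & $1$ & $8$\\
$E_{8}$ & $A_{4}(q^{2})$ & $7$ & $1$ & $4$\\
$E_{8}$ & $E_{6}(q)A_{2}(q)$ & $90$ & $1$ & $10$\\
\hline
\end{tabular}
\end{center}

By \cite[Introduction]{Ru1} (and \cite{KM} for $G_{2}$), a defect group in $\bG^{F}$ is a Sylow $2$-subgroup of a group dual to $C(s)$. It is therefore the direct product of Sylow $2$-subgroups $P_{i}$ of the simply connected groups of the listed types. This gives the last column.

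Ruhstorfer \cite{Ru1} also shows that $P_{i}$ has a unique maximal abelian normal subgroup $T_{i}$, the $2$-part of a maximal torus. The quotient $P_{i}/T_{i}$ is $C_{2}$, $D_{8}$, $D_{8}\times C_{2}$ or $D_{8}\wr C_{2}$, and its automorphism group is a $2$-group. By Thompson's $A\times B$ lemma, a subgroup of $\Aut(P_{i})$ of odd order acts faithfully on $Z(P_{i})$. This centre is cyclic, except that it has rank $2$ in type $A_{5}$. The Krull--Remak--Schmidt theorem and \eqref{e8} now give the bounds for $\alpha$.

Consider $l(b)$. We may assume first that the centre is connected. A $2$-element of $C(s)$ either has a centralizer of type $A$, or has a Levi subgroup $\mathbf{M}$ of $C(s)$ of type $E_{6}A_{2}$ as its centralizer, with $\mathbf{M}$ allowed to be any Levi subgroup of that group. In the second case the element lies in $Z^{\circ}(\mathbf{M})$. So $(*)$ bounds the number of Brauer characters in the series by $|\cE(G,s)|$. This gives the table for $G_{2}$, $F_{4}$ and $E_{8}$. For $E_{7}$ we restrict from the adjoint group, which at most doubles the bound $11\cdot3$.

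For $E_{6}$ we restrict from a regular embedding. If $\alpha=1$, this does not change the number of Brauer characters in a block. In the case $A_{2}(q)^{3}$, the restrictions of the $27$ Deligne--Lusztig characters of the series form a basis of the span of its Brauer characters. Multiplication by a linear character of order $3$ permutes this basis as it permutes the three factors. So it fixes three Brauer characters, and $l(b)\le3\cdot3+24/3=17$.

Every row of the table satisfies \eqref{e7}.

\smallskip
\emph{Case (c).} Let $2^{a}\ge4$ be the larger of the $2$-parts of $q-1$ and $q+1$. We take the defect groups from \cite{E} and \cite{KM}.

In type $E_{7}$ the group $P$ is dihedral of order $2^{a}$, so $l(b)\le3$ and $\sr(P)=2$. If $a\ge3$, then $\Aut(P)$ is a $2$-group. Let $a=2$. Field automorphisms fix the two unipotent characters in $b$. If $\alpha>1$, an extension of $\bar L$ by field automorphisms of odd order would have a block with defect group $P$ and at least $6$ irreducible characters. But a block with a Klein four defect group has exactly $4$. So $\alpha=1$.

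In type $E_{8}$ there are two possibilities for $P$. It may have a cyclic subgroup of order $2^{a+1}$ and index $2$, and then $\Aut(P)$ is a $2$-group. Otherwise it has a self-centralizing normal subgroup $T\cong C_{2^{a}}\times C_{2^{a}}$, on which it induces $\langle\sigma\rangle$ or $\langle\sigma,-1\rangle$, where $\sigma$ interchanges two generators. Comparing centralizer orders in $T$ shows that $T$ is the only abelian subgroup of its order. An automorphism of odd order then centralizes $\sigma$ on $T/\Phi(T)$, and so is trivial. Thus $\alpha=1$ in all these cases.

If $s\neq1$, then $b$ contains three members of $\cE(G,s)$, and $l(b)\le3$ by $(*)$. If $l(b)>1$, then $P$ is not cyclic. So \eqref{e7} holds.

It remains to treat the two unipotent blocks of $E_{8}$, which are complex conjugate. Each contains $8$ unipotent characters. By \cite[Theorem B]{E}, their other characters correspond to unipotent characters outside the principal block of some $C(t)$. Such a $C(t)$ has a factor of type $E_{6}$ or $E_{7}$, and $(*)$ applies unless it has type $E_{7}A_{1}$. That series contributes $4$ characters to each block. Hence $l(b)\le12$.

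To bound the rank, let $z$ be an involution in the centre of the Levi subgroup of type $E_{6}$ which defines $b$. Its centralizer has type $E_{7}A_{1}$. The block of this centralizer defined by the same cuspidal pair induces to $b$. It covers the product of one of the above blocks of $E_{7}$ and the principal block of $SL(2,q)$. Modulo centres both have dihedral defect groups of order at least $4$. Therefore $\sr(P)\ge4$, and \eqref{e7} holds.

This finishes the proof of Theorem \ref{good}.

\section{The proof of Theorem \ref{main}}

We need two lemmas from the Clifford theory of blocks. The first is a consequence of the results in \cite{D1,Ku}.

\begin{lem}\label{inner}
Let $N\lhd G$ have odd index, and suppose that $G$ acts on a block algebra $\F Nb$ by inner automorphisms. Let $B$ be a block of $G$ covering $b$. Then exactly one member of $\IBr(B)$ lies over each member of $\IBr(b)$.
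\end{lem}

\begin{lem}\label{replace}
Let $N\lhd G$, $G=NH$ and $K=N\cap H$. Let $b$ and $b'$ be $H$-invariant blocks of $N$ and $K$. Suppose that an $H$-invariant bimodule $X$ induces a Morita equivalence between $\F Nb$ and $\F Kb'$. Let $B$ be a block of $G$ covering $b$. Then there is a central extension of $H$ by a cyclic group of odd order, inflated from $H/K$, with a block $B'$ covering $b'$ such that $l(B')=l(B)$.
\end{lem}

\begin{proof}
The algebra $\mathcal{B}=\mathrm{End}_{\F G}(\F G\otimes_{\F N}X)^{\mathrm{op}}$ is Morita equivalent to $\F Gb$. It is a crossed product of $H/K$ over $\F Kb'$. Since $X$ is $H$-invariant, its outer action on $\F Kb'$ agrees with that of $\F Hb'$. So $\mathcal{B}$ is obtained from $\F Hb'$ by twisting with a $2$-cocycle whose values lie in
$$Z(\F Kb')^{*}=\F^{*}\times(1+J),$$
where $J$ is the radical of the centre. Let $\mathcal{B}'$ be obtained by twisting with the first component only. Then $\mathcal{B}'$ is a sum of blocks of a central extension of the required kind.

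The two algebras agree modulo the nilpotent ideal generated by $J$, so they have the same simple modules. By \cite[Sections 2 and 3]{D1}, the blocks of such a crossed product correspond to the $H/K$-orbits of blocks of a twisted group algebra. This algebra is the centralizer of the identity component, taken modulo its graded radical. It is the same for $\mathcal{B}$ and $\mathcal{B}'$, with the same action. So the simple modules fall into blocks in the same way.
\end{proof}

Let $B$ be a block of $G$ with defect group $D\ne1$. The reductions of Fong, Reynolds, and K\"ulshammer and Puig \cite{KP} preserve $l(B)$ and $D$. They allow us to assume that $B$ covers a unique block of each normal subgroup, that $Z=O_{2'}(G)$ is central, and that the block $b_{i}$ of each component $L_{i}$ has non-central defect. Put $Q=O_{2}(G)$, so that the generalized Fitting subgroup is $F^{*}=ZQL_{1}\cdots L_{t}$.

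Let $I$ be the set of $i$ for which $b_{i}$ is not good. By Theorem \ref{good}, for $i\in I$ the universal cover of $L_{i}$ is a group $\bG_{i}^{F}$ of odd characteristic.

Let $G^{+}$ be the normal subgroup of those elements which centralize $Q$, induce an inner-diagonal automorphism on $L_{i}$ for $i\in I$, and induce an inner automorphism on $L_{i}$ for $i\notin I$. Since $C_{G}(F^{*})\le F^{*}$, the group $G^{+}F^{*}/F^{*}$ is abelian. Let $N_{2}/F^{*}$ be its Sylow $2$-subgroup.

\smallskip
\noindent\emph{Step 1. Adjoining the diagonal automorphisms of odd order.}
Let $i\in I$. If $\bG_{i}$ has type $A$ or $E_{6}$, let $\hat{\bG}_{i}$ be its central product with a one-dimensional torus, amalgamating $O_{2'}(Z(\bG_{i}))$. Otherwise let $\hat{\bG}_{i}=\bG_{i}$. The component group of $Z(\hat{\bG}_{i})$ is a $2$-group. Hence semisimple elements of odd order in the dual group have connected centralizers.

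Put $\hat L_{i}=\hat{\bG}_{i}^{F}/O_{2}(Z^{\circ}(\hat{\bG}_{i})^{F})$. This group contains $\bG_{i}^{F}$ with cyclic quotient of odd order, and $\Aut(\bG_{i}^{F})$ acts on it.

The group $G$ acts on $E_{0}=\prod_{i\in I}\bG_{i}^{F}$ and on $\hat E_{0}=\prod_{i\in I}\hat L_{i}$. Let $\pi:E_{0}\to G$ be the natural map, and put
$$\hat G=(\hat E_{0}\rtimes G)/\{(x^{-1},\pi(x)):x\in E_{0}\}.$$
Then $G\le\hat G$. The coset space $\Omega=\hat G/G$ is identified with the abelian group $\hat E_{0}/E_{0}$ of odd order, and $\hat G$ acts on it by affine maps.

Let $\mu$ be the group of $|\Omega|$-th roots of unity in $\F$. Let $\mathcal{A}$ be the group of affine maps $\Omega\to\mu$, and put $G^{\sharp}=\mathcal{A}\rtimes\hat G$. Evaluation at the base point is a linear character of $\mathcal{A}$. Its stabilizer is $\mathcal{A}\rtimes G$, to which it extends. By the Fong--Reynolds theorem, $G^{\sharp}$ has a block Morita equivalent to $B$ with defect group $D$.

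Let $N$ be the subgroup generated by $F^{*}$, the constant maps $\mu$ and the image of $\hat E_{0}$. Both $N$ and $NN_{2}$ are normal in $G^{\sharp}$, because $N_{2}$ centralizes $\mathcal{A}$. Choose a block $b$ of $N$ covered by our block. It is $N_2$-invariant. Indeed, every block of $\hat{\bG}_{i}^{F}$ contains a character from the series of an element of odd order, and diagonal automorphisms fix such characters because the centralizer is connected.

Replace $G$ by the stabilizer of $b$ in $G^{\sharp}$, and $B$ by its Fong--Reynolds correspondent. Replace $Z$ by $Z\times\mu$ and $N_{2}$ by $NN_{2}$. Define $G^{+}$ as before, and now write $b_i$ for the block of $\hat L_i$ under $b$ when $i\in I$. We have reached the following situation.
\begin{itemize}
\item $N$ is a central product of $Z$, $Q$, the $L_{i}$ with $i\notin I$, and central quotients of the $\hat L_{i}$ with $i\in I$. The block $b$ is $G$-invariant.
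\item $N_{2}/N$ is a $2$-group, and $G^{+}N_{2}/N_{2}$ has odd order.
\item $N_{2}$ induces inner-diagonal automorphisms on the $\hat L_{i}$, and inner automorphisms on the other factors of $N$.
\item Each element of $G$ acts on $\bigotimes_{i\in I}\F\hat L_{i}$ by a permutation of the factors, followed by automorphisms induced by bijective endomorphisms of the $\hat{\bG}_{i}$, followed by a twist by a linear character.
\end{itemize}

\smallskip
\noindent\emph{Step 2. Passing to Levi subgroups.}
For $i\in I$ let $b_{i}$ lie in the series of the element $s_{i}$ of odd order. Let $\bL_{i}$ be a Levi subgroup of $\hat{\bG}_{i}$ dual to the centralizer of $Z^{\circ}(C(s_{i}))$. This dual is the smallest Levi subgroup containing $C(s_{i})$. Let $e_{i}$ be the central idempotent of $\F\bL_{i}^{F}$ attached to $s_{i}$.

Let $X_{i}$ be the $e_{i}$-part of the middle cohomology of a Deligne--Lusztig variety for $\bL_{i}$. We use three known facts.
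\begin{enumerate}
\item $X_{i}$ induces a Morita equivalence between the sums of blocks of $\hat{\bG}_{i}^{F}$ and of $\bL_{i}^{F}$ attached to $s_{i}$ \cite[Theorem B$'$]{BR}.
\item $X_{i}$ does not depend on the parabolic subgroup used to define it \cite[Theorem 7.2]{BDR}.
\item A defect group of a block of the Levi subgroup is a defect group of the corresponding block \cite[Theorem 7.7]{BDR}. This holds for any connected reductive group.
\end{enumerate}

Let $H$ be the stabilizer in $G$ of the family $(\bL_{i},e_{i})_{i\in I}$. The conjugacy class of $(\bL_{i},e_{i})$ is determined by $b_{i}$, so $G=NH$. The stabilizer of $(\bL_i,e_i)$ in $\hat{\bG}_{i}^{F}$ is $\bL_{i}^{F}$. Thus $K=N\cap H$ is obtained from $N$ by replacing the image of each $\hat L_{i}$ by the image $K_{i}$ of $\bL_{i}^{F}$.

Central elements act in the same way on both sides of $X_{i}$. So the tensor product of the $X_{i}$ and the regular bimodules of the other factors descends to a Morita bimodule between $b$ and a block $b'$ of $K$. It is $H$-invariant. For bijective endomorphisms this follows from (2), as in \cite{Ru2}. For twists it holds because the cohomology is induced from that of the derived group.

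Lemma \ref{replace} now gives a block $B'$ with $l(B')=l(B)$. Put $K_{2}=N_{2}\cap H$. The central extension splits over $K_{2}$, since $K_{2}/K$ is a $2$-group. Its kernel has odd order and plays no role below, so we keep the name $H$ for the extension.

Let $E$ be the product of the components of $K$. These are the $L_{i}$ with $i\notin I$, and the quasi-simple factors of the groups $[\bL_{i},\bL_{i}]^{F}$. The only other possible factors of the latter groups are copies of $SL(2,3)$. By the minimality of $\bL_{i}$, the blocks of these factors covered by $b'$ are isolated.

Fix a block $b''$ of $E$ covered by $B'$. Let $J_{1},\dots,J_{m}$ be the components on which $b''$ has non-central defect, and let $E^{+}$ be their product. By Theorem \ref{good} their blocks are all good. Let $P_{j}$ be a defect group of the block of $J_{j}$, taken modulo $O_{2}(Z(J_{j}))$. The other components of $E$ have centres and outer diagonal automorphism groups of odd order, so their blocks are matrix algebras.

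Put $R=O_{2}(K_{2})$, $R_{0}=R\cap E^{+}$ and $V=R/R_{0}\Phi(R)$.

\smallskip
\noindent\emph{Step 3. A lower bound for the sectional rank.}
We claim that
\begin{equation}\label{e9}
\dim V+\sum_{j=1}^{m}\sr(P_{j})\le\sr(D).
\end{equation}

Let $P'$ be a defect group of $b'$, regarded as a block of $K_{2}$. It contains $R$ and a defect group of a conjugate of $b''$. So it has a section isomorphic to $V\times P_{1}\times\dots\times P_{m}$. The idempotent $b$ is also a block of $N_{2}$, with defect group $D\cap N_{2}$. It is therefore enough to show that $\Br_{P'}(b)\neq0$.

This condition says that $P'$ centralizes an element in the support of $b$. It depends only on the action of $P'$ on the factors of $N$, and it may be tested factor by factor. For the factors which were not changed it follows from $\Br_{P'}(b')\ne0$.

Let $i\in I$, and let $b_{i}'$ be the block of $\bL_{i}^{F}$ corresponding to $b_{i}$. Take a regular embedding $\hat{\bG}_{i}\le\tilde{\bG}$, and put $\tilde{\bL}=\bL_{i}Z(\tilde{\bG})$. The group $P'$ induces inner-diagonal automorphisms which stabilize $(\bL_{i},e_{i})$. So it acts as some $2$-subgroup $\tilde P$ of $\tilde{\bL}^{F}$ does, and $\Br_{\tilde P}(b_{i}')\neq0$. Thus $\tilde P$ lies in a defect group of a block of $\tilde{\bL}^{F}$ covering $b_{i}'$. By (3) it lies in a defect group of the corresponding block of $\tilde{\bG}^{F}$, which covers the invariant block $b_{i}$. Hence $\Br_{\tilde P}(b_{i})\neq0$, and \eqref{e9} follows.

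\smallskip
\noindent\emph{Step 4. The kernel.}
Let $H_{1}$ be the stabilizer of $b''$ in $H$. For each $J_{j}$ let $A_{j}=\Gamma/\Gamma_{0}$ be as in the definition of a good block, chosen compatibly with conjugation. Then $H_{1}$ maps to a direct product $\mathcal{W}$ of groups $A_{j}\wr S_{t_{j}}$, one for each orbit on $\{J_{1},\dots,J_{m}\}$. Let $H_{0}$ be the kernel of the resulting homomorphism $H_{1}\to\mathcal{W}\times GL(V)$. Put $U=O^{2}(H_{0})$ and $M=UE$. We claim that $M/E$ has odd order.

An element of odd order in $H_{0}$ centralizes $V$, and hence $R/R_{0}$. By the definition of a good block it also centralizes $R_{0}$. So $U$ centralizes $R$, and in particular $Q$.

Next, $U$ normalizes every $L_{i}$. This is clear if $i\notin I$, or if $K_{i}$ contains some $J_{j}$. In the remaining case $O_{2}(K_{i})$ is not central in $N$. For either $K_{i}$ has a factor $SL(2,3)$, or $O_{2}(Z(\bL_{i})^{F})$ is a defect group of $b_{i}'$, and hence of $b_{i}$. As $U$ centralizes $O_{2}(K_{i})\le R$, it normalizes $L_{i}$.

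For $i\in I$, the group of graph and field automorphisms of $L_{i}$ has a normal $2$-complement, and $U$ is generated by elements of odd order. For $i\notin I$, the image of $U$ in $\Out(L_{i})$ has odd order by the choice of $\Gamma_{0}$. Hence $U\cap G^{+}$ has odd index in $U$. By Step 1 the same is true of $U\cap K_{2}$.

The group $U\cap K_{2}$ induces a group of outer automorphisms of odd order on every component of $E$. So, with $C=C_{K_{2}}(RE)$, the subgroup $(C\cap M)E$ has odd index in $M$.

An element of $C$ acts on each $\hat{\bG}_{i}$ as an element of $\bL_{i}$. It centralizes the quasi-simple factors of $[\bL_{i},\bL_{i}]^{F}$, and the quaternion subgroups of the factors $SL(2,3)$. So it acts as an element of $Z(\bL_{i})$. It follows that $C$ centralizes $K$. As $K_{2}/K$ is a $2$-group, $C$ is nilpotent, and its Sylow $2$-subgroup lies in $R$.

Since $M$ centralizes $R$, the group $M/E$ has a central Sylow $2$-subgroup. It is generated by elements of odd order, so it has odd order, as claimed.

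\smallskip
\noindent\emph{Step 5. The count.}
The group $M$ centralizes $O_{2}(Z(E))$, so factoring out this subgroup does not change the blocks of $M$. On the quotient, $M$ acts on the block algebra of $b''$ by inner automorphisms. This holds on the $J_{j}$ by the choice of $\Gamma_{0}$, and on the other components because their blocks are matrix algebras.

Let $b_{M}$ be a block of $M$ covering $b''$ and covered by $B'$. Let $H_{2}$ be its stabilizer in $H_{1}$. By Lemma \ref{inner} there is an $H_{2}$-equivariant bijection from $\IBr(b_{M})$ to $Y=\IBr(b'')$. The set $Y$ is the product of the sets of Brauer characters of the good blocks of the $J_{j}$. The Fong--Reynolds theorem and Lemma \ref{clifford} give
$$l(B)=l(B')\le\kappa(H_{2}/M,Y).$$

The group $(H_{0}\cap H_{2})/M$ is a $2$-group acting trivially on $Y$, so by \eqref{e2} we may factor it out. The quotient is a subgroup of $\mathcal{W}\times GL(V)$. Apply \eqref{e2} to the direct factors in turn. The blocks of the $J_{j}$ are good, so the factors of $\mathcal{W}$ contribute at most $2^{\sum\sr(P_{j})}$, and strictly less if $m>0$. By Theorem \ref{linear}, the last factor contributes at most $|V|$, and strictly less if $V\ne0$.

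If $m=0$ and $V=0$, then $l(B)=1<2^{\sr(D)}$. Otherwise \eqref{e9} gives
$$l(B)<2^{\dim V+\sum\sr(P_{j})}\le2^{\sr(D)}.$$

This completes the proof of Theorem \ref{main}.

\smallskip
Finally, $k(B)$ is the sum of the numbers $l(b_{u})$ over the conjugacy classes of $B$-subsections $(u,b_{u})$. There are at most $k(D)$ such classes, and each $b_{u}$ has a non-trivial defect group conjugate to a subgroup of $D$. So Theorem \ref{ordinary} follows from Theorem \ref{main}.

\end{document}
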